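\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sd}{\sqrt{\delta}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Dist}{{\bf D}}
\DeclareMathOperator{\NONMANIP}{NONMANIP}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\nl}{nl}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{A quantitative Gibbard-Satterthwaite theorem with optimal exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mossel and R\'acz proved that a social choice function on $n$ voters and $k\ge3$ alternatives which is $\eps$-far from nonmanipulable can be manipulated at a random profile with probability at least $\eps^{15}/(10^{39}n^{67}k^{166})$.

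We improve this to $\Omega(\eps^2/\sqrt n)$, with no dependence on $k$. Both exponents are best possible: an example matches the bound up to a factor $\sqrt{\log(1/\eps)}$ for every $k$. If voters may only swap two adjacent alternatives, we obtain $\Omega(\eps^2/(k^8\sqrt n))$. It follows that for fixed $k$ and $\eps$, an anonymous rule has $\Omega(\sqrt n)$ manipulating voters on average, which answers a question of Mossel and R\'acz.

The proof rests on a robust form of Harris's inequality and a direct analysis of the boundaries between three groups of alternatives.
\end{abstract}

\section{Introduction}

A voting rule is strategyproof if no voter can ever gain by misreporting her preferences. Gibbard~\cite{Gib} and Satterthwaite~\cite{Sat} showed that when there are at least three possible winners, only dictatorships have this property. Their theorem produces a single profile at which someone can gain. It leaves open the possibility that such profiles are too rare to matter, or that manipulations are too hard to find~\cite{BTT}.

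Friedgut, Kalai, Keller and Nisan~\cite{FKKN} asked how likely manipulation is when $n$ voters rank $k$ alternatives uniformly at random and the rule is $\eps$-far from the trivial ones. For $k=3$ they proved a lower bound of order $\eps^6/n$, and of order $\eps^2/n$ for neutral rules. Dobzinski and Procaccia~\cite{DP} treated Pareto optimal rules for two voters. Isaksson, Kindler and Mossel~\cite{IKM} obtained $\eps^2/(10^4n^3k^{30})$ for neutral rules with $k\geq4$. Mossel and R\'acz~\cite{MR} then removed all extra hypotheses, with the bound $\eps^{15}/(10^{39}n^{67}k^{166})$, and asked for the correct order of magnitude. As far as we know, theirs is the best general bound to date, and no bound better than order $1/n$ was known even for $k=3$ and fixed $\eps$.

In this paper we determine the correct exponents of $n$, $k$ and $\eps$.

\subsection{Basic setup}

A \emph{social choice function} (SCF) is a map $f:S_k^n\to[k]$, where $S_k$ is the set of rankings of $[k]$. Throughout, the profile $\sigma\in S_k^n$ is uniformly random. The distance between SCFs is $\Dist(f,g)=\p(f(\sigma)\neq g(\sigma))$.

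\begin{definition}[Manipulation]
Voter $i$ can \emph{manipulate} at $\sigma$ if $\sigma_i$ ranks $f(\sigma_i',\sigma_{-i})$ above $f(\sigma)$ for some $\sigma_i'$. She can \emph{$r$-manipulate} if such a $\sigma_i'$ arises from $\sigma_i$ by permuting at most $r$ adjacent alternatives. Let $N(\sigma)$ and $N_r(\sigma)$ count these voters, and let $M=\{N\geq1\}$ and $M_r=\{N_r\geq1\}$.
\end{definition}

Let $x^{a,b}\in\{0,1\}^n$ indicate the voters who prefer $a$ to $b$. For nonempty $H\subseteq[k]$, let $\tp_H(\sigma_i)$ be the favorite of voter $i$ in $H$. We call this SCF a \emph{dictator on $H$}. The class $\NONMANIP$ of nonmanipulable SCFs consists of the dictators and the SCFs with values in a pair $\{a,b\}$ for which $\one\{f=a\}$ is an increasing function of $x^{a,b}$.

We write $X\lesssim Y$ or $X=O(Y)$ if $X$ is at most an absolute constant times $Y$. These constants never depend on $n$, $k$ or $f$.

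\subsection{Our main result}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Let $n\geq1$ and $k\geq3$, and let $f:S_k^n\to[k]$ satisfy $\Dist(f,\NONMANIP)\geq\eps$. Then
\[
\E\sqrt N\geq c_0\eps^2\qquad\text{and}\qquad\E\sqrt{N_2}\geq\frac{c_0\eps^2}{k^8}.
\]
In particular,
\[
\p(\sigma\in M)\geq\frac{c_0\eps^2}{\sqrt n}\qquad\text{and}\qquad\p(\sigma\in M_4)\geq\p(\sigma\in M_2)\geq\frac{c_0\eps^2}{k^8\sqrt n}.
\]
\end{theorem}

Since $N_2\geq\sqrt{N_2}$, a random adjacent swap by a random voter is a successful manipulation with probability at least $c_0\eps^2/(nk^9)$. The next result shows that the bound on $\p(\sigma\in M)$ is nearly attained.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c_1>0$ such that whenever $k\geq3$ and $e^{-c_1n}\leq\eps\leq c_1$, some $f:S_k^n\to[k]$ satisfies
\[
\Dist(f,\NONMANIP)\geq\eps\qquad\text{and}\qquad\p(\sigma\in M)\lesssim\frac{\eps^2\sqrt{\log(1/\eps)}}{\sqrt n}.
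\]
\end{theorem}

\subsection{Discussion}

\noindent\textbf{How tight the bounds are.} For fixed small $\eps$, the least possible probability of manipulation is $\Theta(1/\sqrt n)$, uniformly in $k$. The exponent $2$ of $\eps$ cannot be lowered. We have not been able to close the remaining gap of $\sqrt{\log(1/\eps)}$, and we have not computed $c_0$.

For $M_2$ some loss in $k$ is unavoidable. If a single voter elects $a$ when she ranks $a$ in the top half, and elects $b$ otherwise, then $\eps$ is of constant order while $\p(\sigma\in M_2)\leq2/k$. We do not claim that the exponent $8$ is optimal.

\medskip
\noindent\textbf{Anonymous rules.} A SCF is \emph{anonymous} if it is invariant under permuting the voters. Mossel and R\'acz~\cite[Section~9]{MR} asked whether such rules have $\Omega(\sqrt n)$ manipulating voters on average, as plurality does. One must of course exclude rules that are nearly nonmanipulable. With this proviso the answer is yes.

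\begin{corollary}\label{cor:anon}
Fix $k\geq3$ and $\eps>0$. For all large $n$, every anonymous $f$ with $\Dist(f,\NONMANIP)\geq\eps$ satisfies $\E N\gtrsim\eps^2\sqrt{n/k!}$.
\end{corollary}

\subsection{Proof techniques}

\noindent\textbf{From single voters to all voters.} We first show that if $\E\sqrt N$ is small, then the winner is stable under certain resamplings of \emph{all} the votes at once. Friedgut et al.~\cite{FKKN} proved a statement of this kind for $k=3$ using Harris's inequality~\cite{Har}, with an error of order $\E N$. Our robust Harris inequality has error $\E\sqrt N$, the boundary measure of Talagrand~\cite{Tal}, and holds on arbitrary product spaces. The first feature gives the factor $\sqrt n$, and the second avoids any loss in $k$. The square root is gained by random restrictions, an idea we take from Eldan, Kindler, Lifshitz and Minzer~\cite{EKLM}.

\medskip
\noindent\textbf{Boundaries between three groups.} At this point~\cite{FKKN} appeals to a quantitative Arrow theorem, where a cubic loss is unavoidable~\cite{Kel}. We argue directly instead. Suppose the winner is $a$, one set of voters can replace $a$ by $b$, and a disjoint set can replace $a$ by $c$. If neither move changes anybody's order of $b$ and $c$, we reach a contradiction. This is the pivotal voter argument of Barber\`a~\cite{Bar}, which also underlies the ``boundaries of boundaries'' of~\cite{MR}. We carry it out for coalitions, and for groups of alternatives, with a coupling that makes the two moves independent. This independence replaces the reverse hypercontractivity used in~\cite{MR}.

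\medskip
\noindent\textbf{Domination.} The previous step shows that near a boundary which is not governed by a dictator, the winner stays the winner however a third group is repositioned. We say that it dominates that group. Two groups cannot each dominate the other with probability $\eps$, except at a cost of order $\eps^2$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains preliminaries and states a structure theorem for ``consistent'' SCFs. Sections~\ref{sec:harris} and~\ref{sec:local} deduce consistency from the smallness of $\E\sqrt N$ and $\E\sqrt{N_2}$. Sections~\ref{sec:dict}--\ref{sec:structure} prove the structure theorem. Section~\ref{sec:end} completes the proofs of the results above, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries: definitions and previous technical results}\label{sec:prelim}

\subsection{Utilities}

We generate $\sigma$ from an $n\times k$ matrix $u$ of independent uniform variables on $[0,1]$: voter $i$ prefers $a$ to $b$ if $u_{i,a}>u_{i,b}$. For $D\subseteq[k]$, let $u_D$ denote the columns in $D$ and $u_{-D}$ the others. Let $u^D$ be $u$ with the columns in $D$ resampled independently. Put
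\[
F_D=\one\{f\in D\},\qquad p_D=\E F_D,\qquad t_D=\E[F_D\mid u_{-D}].
\]
We drop the braces around singletons. Let $\cL_d$ be the $\sigma$-algebra generated by $u_d$ and all the vectors $x^{d,d'}$. Given $\cL_d$, the remaining entries of $u$ are independent.

Write $v(F\mid\mathcal A)=\E\Var(F\mid\mathcal A)$. This is the squared $L^2$ distance from $F$ to the $\mathcal A$-measurable functions. If $F$ is Boolean, rounding $\E[F\mid\mathcal A]$ gives a Boolean $\mathcal A$-measurable function that differs from $F$ with probability at most $2v(F\mid\mathcal A)$.

\subsection{Nonlinear weight}

A function of $n$ independent rows has an orthogonal decomposition $F=\sum_{S\subseteq[n]}F^S$ (see~\cite[Chapter~8]{OD}). Put
\[
W_i(F)=\|F^{\{i\}}\|_2^2,\qquad W(F)=\sum_{|S|\geq2}\|F^S\|_2^2.
\]
Let $\Delta_IF$ be $F$ minus its average over the rows in $I$. If $(I,J)$ is a uniformly random partition of $[n]$, then
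\begin{equation}\label{eq:W}
\tfrac12W(F)\leq\E\|\Delta_I\Delta_JF\|_2^2\leq W(F),\qquad
4\|\Delta_I\Delta_JF\|_2^2=\E\bigl(F^{00}-F^{01}-F^{10}+F^{11}\bigr)^2.
\end{equation}
Here the four terms use two independent samples of the rows in $I$ and two of the rows in $J$. At most four alternatives win at these four points, so Cauchy--Schwarz gives
\begin{equation}\label{eq:Wsum}
W(F_C)\leq8\sum_{c\in C}W(F_c).
\end{equation}
We also need the nonlinear weight with respect to the columns in $C$ alone,
\[
\nl_C=\sum_{c\in C}W\bigl(F_c(u_{-C},\cdot)\bigr).
\]
This is a function of $u_{-C}$, and $0\leq\nl_C\leq t_C$.

\subsection{Maximal correlations}

\begin{lemma}\label{lem:corr}
Let $a,b,c$ be distinct.
\begin{itemize}
\item[(a)] If $F$ is $\cL_c$-measurable, then $\Var F\lesssim v(F\mid u_{-c})$.
\item[(b)] For every $F$, $v(F\mid x^{a,b})\lesssim v(F\mid\cL_a)+v(F\mid\cL_b)$.
\item[(c)] The maximal correlation of $x^{a,b}$ and $x^{a,c}$ is $1/3$. Hence $\Var F\lesssim v(F\mid x^{a,b})+v(F\mid x^{a,c})$.
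\end{itemize}
\end{lemma}

\begin{proof}
If $\mathcal A$ and $\mathcal B$ have maximal correlation $\lambda$, then $(1-\lambda)\Var F\leq v(F\mid\mathcal A)+v(F\mid\mathcal B)$. Maximal correlation does not grow under independent products~\cite{Wit}. So it suffices to bound it away from $1$ for one voter. Part (c) is then immediate.

For $z\in(0,1)$ and $T\subseteq[k]$, let $\chi_z^T=\prod_{d\in T}(\one\{u_d<z\}-z)/\sqrt{z(1-z)}$. For $z'<z$, the inner product of $\chi_z^T$ and $\chi_{z'}^{T'}$ is $0$ if $T\ne T'$, and is $\rho(z,z')^{|T|}$ otherwise, where
\[
\rho(z,z')^2=\frac{z'(1-z)}{z(1-z')}\leq\frac{z'}z.
\]

For (a), write $F=\sum_T\phi_T(z)\chi_z^T$ with $z=u_c$, and assume $\E F=0$. Extending $\rho$ symmetrically,
\[
\|\E[F\mid u_{-c}]\|_2^2=\sum_{T\neq\emptyset}\iint\phi_T(z)\phi_T(z')\rho^{|T|}\,dz\,dz'\leq\Bigl(\iint\rho^2\Bigr)^{1/2}\|F\|_2^2\leq2^{-1/2}\|F\|_2^2.
\]

For (b), condition on $z=u_a>u_b=z'$, and expand two functions of mean zero as $\sum_T\phi_T(z)\chi_z^T$ and $\sum_T\psi_T(z')\chi_{z'}^T$. Their inner product is $\sum_T\E[\phi_T(z)\psi_T(z')\rho^{|T|}]$. Since $\E[\rho^2\mid z]\leq1/2$, a term with $T\neq\emptyset$ is at most $2^{-1/2}\|\phi_T\|_2\|\psi_T\|_2$. For $T=\emptyset$, the pair $(z,z')$ has maximal correlation $1/2$. Indeed, each of the two conditional expectations maps a monic polynomial of degree $j$ to a polynomial of degree $j$ with leading coefficient $1/(j+1)$.
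\end{proof}

\subsection{Directed isoperimetry}

For Boolean $g$ on a discrete cube, let $\dist(g)$ be its distance from the increasing Boolean functions. The following theorem is due to Khot, Minzer and Safra~\cite{KMS} up to a logarithm, which was removed in~\cite[Theorem~2.7]{PRW}; see also~\cite{BKR}.

\begin{theorem}\label{thm:KMS}
Let $g:\{0,1\}^m\to\{0,1\}$. Assign each edge along which $g$ decreases to one of its two endpoints, and let $I(x)$ be the number of edges assigned to $x$. Then $\dist(g)\lesssim\E\sqrt{I}$.
\end{theorem}

\subsection{Consistency}

\begin{definition}\label{def:cons}
A SCF $f$ is \emph{$\delta$-consistent} if the following hold.
\begin{itemize}
\item[(C1)] For every $D$ and every function $b=b(u_D)$ with values in $D$,
\[
\sum_{d\in D}\E\bigl[\one\{b=d\}\Var(F_d\mid u_D,\cL_d)\bigr]\leq\delta.
\]
\item[(C2)] For every $D$, the probability that $f(u)$ and $f(u^D)$ are distinct and both lie outside $D$ is at most $\delta$.
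\item[(C3)] There are nonempty sets $H_i=H_i(\sigma_{-i})$ such that $f^{(i)}=\tp_{H_i}(\sigma_i)$ and $w_i=\p(f\neq f^{(i)}\mid\sigma_i)$ satisfy $\sum_i\E w_i^2\leq\delta$.
\end{itemize}
\end{definition}

Condition (C1) says that whether $b$ wins depends only on who is ranked above $b$. Condition (C2) says that moving the alternatives in $D$ does not decide between two others. Condition (C3) implies $\Dist(f,f^{(i)})\leq\sd$ for each $i$.

\begin{theorem}\label{thm:structure}
A $\delta$-consistent SCF is within $O(\sd)$ of a dictator, or of a SCF that takes values in some pair $\{a,b\}$ and depends only on $x^{a,b}$.
\end{theorem}

\section{A robust Harris inequality}\label{sec:harris}

Let $\omega=(\omega_1,\dots,\omega_n)$ have independent coordinates. Let $F,G,m_1,\dots,m_n$ be functions of $\omega$ with values in $[0,1]$, and put $\kappa=\E(\sum_im_i^2)^{1/2}$.

\begin{lemma}\label{lem:Q}
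Let $w_i=\E[m_i\mid\omega_i]$ and $Q=\sum_i\E w_i^2$. Then $\min(Q,\sqrt Q)\leq4\kappa$.
\end{lemma}

\begin{proof}
Assume $Q>0$. Call $i$ \emph{good} at $\omega$ if $\sum_{j\neq i}w_j^2\one\{w_j\leq w_i\}\leq Q+\sqrt{2Q}$. Given $\omega_i$, this sum has mean at most $Q$ and variance at most $w_i^2Q$. By Chebyshev's inequality, $i$ fails to be good with conditional probability at most $w_i^2/2\leq w_i/2$. Hence $\E[m_i\one\{i\text{ good}\}\mid\omega_i]\geq w_i/2$.

Considering the good index with the largest $w_i$, we get $\sum_{i\text{ good}}w_i^2\leq(1+\sqrt Q)^2$ at every $\omega$. Therefore $Q/2\leq\E\sum_{i\text{ good}}m_iw_i\leq\kappa(1+\sqrt Q)$.
\end{proof}

For $S\subseteq[n]$ and $i\notin S$, define
\[
D_iF=\E[F\mid\omega_{S\cup\{i\}}]-\E[F\mid\omega_S],\quad
\Gamma_S=\sum_{i\notin S}\E[D_iF\,D_iG\mid\omega_S],\quad
\kappa_S=\E\Bigl[\Bigl(\sum_{i\notin S}m_i^2\Bigr)^{1/2}\Bigm|\omega_S\Bigr].
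\]
By orthogonality $\sum_{i\notin S}\E[(D_iF)^2\mid\omega_S]\leq1$, and likewise for $G$. So $|\Gamma_S|\leq1$.

Let $S$ omit each index independently with probability $\theta$. Differentiating $\E\bigl[\E[F\mid\omega_S]\,\E[G\mid\omega_S]\bigr]$ in $\theta$ gives the first formula below. The second follows from Jensen's inequality, which gives $\E\kappa_S\leq\sqrt\theta\,\kappa$.
\begin{equation}\label{eq:cov}
\Cov(F,G)=\int_0^1\E\Gamma_S\,\frac{d\theta}\theta,\qquad\int_0^1\E\kappa_S\,\frac{d\theta}\theta\leq2\kappa.
\end{equation}

\begin{lemma}\label{lem:harris}
Suppose that for each $i$ there are functions $F^{(i)},G^{(i)}$ with $|F-F^{(i)}|\leq m_i$ and $|G-G^{(i)}|\leq m_i$, such that
\[
\Cov_{\omega_i}\bigl(F^{(i)}(\omega_i,y),G^{(i)}(\omega_i,y')\bigr)\geq0\qquad\text{for all values }y,y'\text{ of }\omega_{-i}.
\]
Then $\Cov(F,G)\geq-28\kappa$.
\end{lemma}

\begin{proof}
Put $r_i=F-F^{(i)}$ and $r_i'=G-G^{(i)}$. We have
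\[
D_iF\,D_iG=D_iF^{(i)}D_iG^{(i)}+D_ir_i\,D_iG+D_ir_i'\,D_iF-D_ir_i\,D_ir_i'.
\]
Given $\omega_S$, the first term has nonnegative mean by hypothesis. Hence $\Gamma_S\geq\Lambda_S-Q_S$, where
\[
\Lambda_S=\sum_{i\notin S}\E[r_iD_iG+r_i'D_iF\mid\omega_S],\qquad Q_S=\sum_{i\notin S}\E\bigl[\E[m_i\mid\omega_{S\cup\{i\}}]^2\bigm|\omega_S\bigr].
\]
Also $|\Lambda_S|\leq2\sqrt{Q_S}$ by Cauchy--Schwarz. So if $Q_S\geq1$, then $\Gamma_S\geq-1\geq\Lambda_S-3\sqrt{Q_S}$. In both cases Lemma~\ref{lem:Q}, applied given $\omega_S$, yields $\Gamma_S\geq\Lambda_S-12\kappa_S$.

To bound $\Lambda_S$ we average over $S$ first. Fix $\omega$, and view $S\mapsto\E[G\mid\omega_S]\in[0,1]$ as a function on the biased cube. Its first-level Fourier coefficients are $\sqrt{\theta(1-\theta)}\,\phi_i$, where $\phi_i=\E_S[D_iG\mid i\notin S]$. Bessel's inequality gives $\sum_i\phi_i^2\leq1/(4\theta(1-\theta))$ at every $\omega$. The same holds for $F$. By Cauchy--Schwarz in $i$,
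\[
\frac{|\E\Lambda_S|}\theta\leq\frac\kappa{\sqrt{\theta(1-\theta)}}.
\]
Now \eqref{eq:cov} gives $\Cov(F,G)\geq-(24+\pi)\kappa$.
\end{proof}

\begin{corollary}\label{cor:global}
If $\kappa=\E\sqrt N\leq1$, then $f$ is $O(\kappa)$-consistent.
\end{corollary}

\begin{proof}
Let $H_i$ be the range of $f(\cdot,\sigma_{-i})$, and let $m_i=\one\{f\neq f^{(i)}\}$. Then $m_i=1$ exactly when voter $i$ can manipulate, so $\sum_im_i^2=N$. Lemma~\ref{lem:Q} gives (C3).

For (C1), condition on $u_D$ and $\cL_b$. The rows stay independent, and $\one\{f^{(i)}=b\}$ no longer depends on row $i$. Apply Lemma~\ref{lem:harris} to $F=F_b$ and $G=1-F_b$, and average.

For (C2), condition on $u_{-D}$, and let $D_1,D_2$ partition $[k]\setminus D$. The indicators $\one\{f^{(i)}\in D_1\}$ and $\one\{f^{(i)}\in D_2\}$ are decreasing in the entries $(u_{i,d})_{d\in D}$. By Harris's inequality~\cite{Har}, decreasing functions of independent real variables are nonnegatively correlated. So Lemma~\ref{lem:harris} applies to $F_{D_1}$ and $F_{D_2}$, whose product is zero. After averaging,
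\[
\p\bigl(f(u)\in D_1,\ f(u^D)\in D_2\bigr)\leq28\kappa.
\]
A uniformly random partition gives (C2) with $\delta=112\kappa$.
\end{proof}

\section{Adjacent transpositions}\label{sec:local}

We now prove the analogue of Corollary~\ref{cor:global} for $N_2$. Call a profile \emph{marked} for voter $i$ if she can $2$-manipulate there. We use the following observation~\cite[Lemma~7.1]{IKM}. If an adjacent transposition by voter $i$ changes the outcome from $a$ to $b$, then either it moves $b$ above $a$, or one of the two profiles is marked for $i$.

\begin{lemma}\label{lem:chain}
In the setting of Section~\ref{sec:harris}, let each $\omega_i$ be uniform on an interval of at most $\ell$ integers, and let $F,G,m_i$ be Boolean. Suppose that whenever adding $1$ to $\omega_i$ increases $F$ or $G$, we have $m_i=1$ at one of the two points. Then $\Cov(F,G)\geq-12\ell\kappa$.
\end{lemma}

\begin{proof}
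Fix $S$ and $\omega_S$. As a function of $\omega_i$, $D_iF$ has total upward variation at most $\mu_i=2\ell\,\E[m_i\mid\omega_S]$. So it is a decreasing function plus a function with values in $[0,\mu_i]$. The same holds for $D_iG$. Expanding as in Lemma~\ref{lem:harris}, we get $\Gamma_S\geq-2\|\mu\|_2-\|\mu\|_2^2$, where $\mu=(\mu_i)_{i\notin S}$. Since also $\Gamma_S\geq-1$, we have $\Gamma_S\geq-3\|\mu\|_2\geq-6\ell\kappa_S$. Apply \eqref{eq:cov}.
\end{proof}

\begin{lemma}\label{lem:local}
If $\kappa_2=\E\sqrt{N_2}\leq1$, then $f$ is $O(k^6\kappa_2)$-consistent.
\end{lemma}

\begin{proof}
\textbf{(C1).} Fix $b\neq d$. Condition on $x^{b,d}$ and on each voter's ranking of $[k]\setminus\{d\}$. The positions of $d$ are then independent and uniform on intervals, and any step that changes $F_b$ has a marked endpoint. Lemma~\ref{lem:chain} for $F_b$ and $1-F_b$ bounds the expected conditional variance by $O(k\kappa_2)$. Conditioning on more, we get $v(F_b\mid u_{-d},x^{b,d})\lesssim k\kappa_2$. By the Efron--Stein inequality over the columns $d$, $\sum_bv(F_b\mid\cL_b)\lesssim k^3\kappa_2$. This implies (C1).

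\textbf{(C2).} Let $D_1,D_2$ partition $[k]\setminus D$. For $E\subseteq D$ put $\Phi(E)=\E[F_{D_1}(u)F_{D_2}(u^E)]$, so that $\Phi(\emptyset)=0$. It suffices to prove $\Phi(E\cup\{d\})\leq\Phi(E)+O(k\kappa_2)$ for $d\in D\setminus E$.

In each row, condition on the relative order of all entries of $u$ and $u^E$ outside column $d$. This leaves $\ell\leq2k$ slots for $d$. In $\Phi(E)$, the alternative $d$ occupies the same uniform slot in both matrices. In $\Phi(E\cup\{d\})$, the two slots equal $(j,j')$ with probability $(1+\one\{j=j'\})/(\ell(\ell+1))$. Equivalently, they are equal and uniform with probability $1/(\ell+1)$, and independent and uniform otherwise.

Condition also on which rows are of the first kind, and on their slots. Then $\Phi(E)-\Phi(E\cup\{d\})$ is an average of covariances of $F_{D_1}(u)$ and $F_{D_2}(u^E)$, viewed as functions of the slots in the other rows. If raising $d$ by one slot increases either function, one of the profiles involved is marked. Apply Lemma~\ref{lem:chain}, with $m_i$ indicating that $u$ or $u^E$ is marked for $i$.

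\textbf{(C3).} Fix $\sigma_{-i}$, let $g=f(\cdot,\sigma_{-i})$, and put $H=\{a:\p(g=a\mid a\text{ is first})\geq1/2\}$. Given a ranking $\tau$ and an alternative $a$, consider the following path. Move $a$ up step by step to the top, reaching $\tau^a$. Then apply a uniformly random permutation of positions $2,\dots,k$, written as a product of at most $k^2$ adjacent transpositions.

Suppose that for every $a$ this path has a marked point with probability less than $1/2$. Then its first part has no marked point. Also $g(\tau^a)=a$ if and only if $a\in H$, because a change of $\one\{g=a\}$ on the second part forces a marked point. Let $b=g(\tau)$. Then $g(\tau^b)=b$, so $b\in H$. For $a$ above $b$ we have $g(\tau^a)=b$, so $a\notin H$. Thus $g(\tau)=\tp_H(\tau)$.

Let $H_i=H$, or any singleton if $H$ is empty. Let $m_i$ indicate the profiles marked for $i$. Indexing the paths by the position of $a$, we have shown that
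\[
\one\{f\neq f^{(i)}\}(\tau,\sigma_{-i})\leq\sum_\pi\nu(\pi)\,m_i(\tau\circ\pi,\sigma_{-i}),
\]
where $\nu$ is a fixed measure of total mass $O(k^3)$ on permutations of positions. Hence $\|w_i\|_2\lesssim k^3\|\E[m_i\mid\sigma_i]\|_2$. Lemma~\ref{lem:Q} now gives (C3).
\end{proof}

\section{Nonlinearity and dictators}\label{sec:dict}

In Sections~\ref{sec:dict}--\ref{sec:structure}, $f$ is $\delta$-consistent, and we may assume $0<\delta\leq1/4$.

\subsection{Dependence on a single column}

\begin{lemma}\label{lem:sum}
$\sum_dv(F_d\mid\cL_d)\lesssim\sd$.
\end{lemma}

\begin{proof}
Fix $D$, and put $q_d=\E[F_d\mid u_D]$ for $d\in D$. Let $b$ maximize $q_d$, and let $q=\sum_{d\neq b}q_d$. Then $q^2\leq\sum_{d\neq d'}q_dq_{d'}$, so $\E q\leq\sd$ by (C2); compare~\cite[Section~4]{FKKN}. Together with (C1), this gives
\[
\sum_{d\in D}v(F_d\mid u_D,\cL_d)\leq2\sd.
\]
For $d\in D$, let $D'=([k]\setminus D)\cup\{d\}$. The Efron--Stein inequality for two blocks gives
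\[
v(F_d\mid\cL_d)\leq v(F_d\mid u_D,\cL_d)+v(F_d\mid u_{D'},\cL_d).
\]
If $D$ is uniformly random and conditioned to contain $d$, then $D'$ has the same law as $D$. Average over $D$ and sum over $d$.
\end{proof}

\begin{corollary}\label{cor:glue}
For all $C\subseteq[k]$ and $c\in[k]$,
\[
\sum_{d\in C}W(F_d)\lesssim\E\nl_C+\sd\qquad\text{and}\qquad\Var F_c\lesssim\E[t_c(1-t_c)]+\sd.
\]
\end{corollary}

\begin{proof}
Let $\tilde F=\E[F_d\mid\cL_d]$. Let $\Delta_I^d$ subtract the average over the entries $(u_{i,d})_{i\in I}$ only. Applying Lemma~\ref{lem:corr}(a) to the rows in $I$ and to the rows in $J$ in turn, we get $\|\Delta_I\Delta_J\tilde F\|_2\lesssim\|\Delta_I^d\Delta_J^d\tilde F\|_2$. Moreover $\|\Delta_I^d\Delta_J^dF_d\|_2^2\leq\E W(F_d(u_{-C},\cdot))$ for $d\in C$. The first claim follows from \eqref{eq:W} and Lemma~\ref{lem:sum}. The second follows directly from Lemmas~\ref{lem:corr}(a) and~\ref{lem:sum}.
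\end{proof}

\subsection{Nonlinearity away from dictators}

\begin{lemma}\label{lem:small}
Let $|T|\leq2$, $C\subseteq[k]\setminus T$ and $q=1-p_T$. Then $W(F_C)\geq p_C-O(q^{3/2}+\delta)$.
\end{lemma}

\begin{proof}
If $H_i\not\subseteq T$, then $f^{(i)}\notin T$ with probability at least $1/3$ over $\sigma_i$. Hence
\[
\phi_i:=\E[F_C\mid\sigma_i]\leq\p(H_i\not\subseteq T)+w_i\leq3q+3\E w_i+w_i.
\]
So $\psi_i=\min(\phi_i,3q)$ satisfies $\sum_i\|\phi_i-\psi_i\|_2^2\leq16\delta$.

Let $L=\sum_i(\psi_i-\E\psi_i)$ and $V=\Var L$. By independence, $\E L^4\leq3V^2+9q^2V$. Both $\psi_i$ and $\phi_i-\psi_i$ are increasing functions of $\phi_i$, so
\[
V\leq\sum_i\Cov(\phi_i,\psi_i)=\E[F_CL]\leq q^{3/4}(3V^2+9q^2V)^{1/4}.
\]
Thus $V\lesssim q^{3/2}$. Finally, $W(F_C)=p_C-p_C^2-\sum_i\Var\phi_i$ and $\sum_i\Var\phi_i\leq2V+32\delta$.
\end{proof}

The first half of the next proof is a version of the theorem of Friedgut, Kalai and Naor~\cite{FKN}. We use the identity $\Dist(\tp_G,\tp_H)=|G\triangle H|/|G\cup H|$ for dictators of the same voter.

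\begin{lemma}\label{lem:FKN}
If $\beta\leq p_C\leq1-\beta$, then $f$ is within $K_\beta(W(F_C)+\sd)$ of a dictator, where $K_\beta$ depends only on $\beta$.
\end{lemma}

\begin{proof}
Here implied constants may depend on $\beta$. Write $F=F_C$. We may assume that $\zeta=W(F)+\sd$ is small in terms of $\beta$.

For a partition $(I,J)$, write $F=L+\rho$, where $\rho=\Delta_I\Delta_JF$ and $L=p_C+\phi+\psi$. Here $\phi$ and $\psi$ have mean zero and depend on the rows in $I$ and $J$, respectively. Since $F^2=F$, we have $L^2=F-\rho(F+L)$. Taking the inner product with $\phi\psi$,
\[
2\|\phi\|_2^2\|\psi\|_2^2=\E[\rho(1-F-L)\phi\psi]\leq2\|\rho\|_2\|\phi\|_2\|\psi\|_2.
\]
So $\|\phi\|_2^2\|\psi\|_2^2\leq W(F)$. Averaging over partitions gives $\sum_{i\neq j}W_i(F)W_j(F)\leq4W(F)$. Since $\sum_iW_i(F)\gtrsim1$, the voter $i$ with the largest $W_i(F)$ has $v(F\mid\sigma_i)\lesssim\zeta$. The same bound then holds for $\one\{f^{(i)}\in C\}$.

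The conditional mean of this indicator given $\sigma_{-i}$ is $|H_i\cap C|/|H_i|$, which therefore has variance $O(\zeta)$. So it lies in $[\beta/2,1-\beta/2]$ except with probability $O(\zeta)$.

Let $G,G'$ be two sets for which this ratio lies in $[\beta/2,1-\beta/2]$. Given that the top element of $G\cup G'$ is a specified element outside $G'$, the alternative $\tp_{G'}$ is uniform in $G'$, and symmetrically. Hence $\one\{\tp_G\in C\}$ and $\one\{\tp_{G'}\in C\}$ differ with probability at least $(\beta/2)\Dist(\tp_G,\tp_{G'})$. Taking $G,G'$ to be independent copies of $H_i$ gives $\E\Dist(\tp_G,\tp_{G'})\lesssim\zeta$. Now fix a suitable $G'$.
\end{proof}

\subsection{Dealing with approximate dictators}

\begin{lemma}\label{lem:near}
There is an absolute $\eps_1>0$ such that if $f$ is within $\eps_1$ of a dictator on a set $H$ with $h=|H|\geq3$, then $f$ is within $O(\sd)$ of a dictator.
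\end{lemma}

\begin{proof}
Assume that the dictator is voter $1$ and that $\sd\leq\eps_1$. Write $G=H_1(\sigma_{-1})$. Then $\E\min(1,|G\triangle H|/h)\lesssim\eps_1$.

For $d\notin U\subseteq[k]$, let $\Phi_{d,U}=\one\{d\in G,\ G\cap U=\emptyset\}$. This indicates that $f^{(1)}=d$ when $U$ is the set that voter $1$ ranks above $d$. Lemma~\ref{lem:sum} therefore gives
\begin{equation}\label{eq:Phi}
\sum_d\int_0^1\E_U\,v(\Phi_{d,U}\mid\cL_d)\,d\lambda\lesssim\sd,
\end{equation}
where $U$ contains each element of $[k]\setminus\{d\}$ independently with probability $\lambda$.

Now choose $\lambda$ uniformly in $[1/(2h),1/h]$ and distinct $b_1,b_2,b_3$ uniformly in $H$. Let $U$ contain each element of $[k]\setminus H$ with probability $\lambda$. The laws of $(b_j,\lambda,U)$ and $(b_j,\lambda,U\cup\{b_l\})$ have bounded density with respect to the measure in \eqref{eq:Phi}. For $j\ne l$ put
\[
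Y_{jl}=1-\Phi_{b_j,U}\Phi_{b_l,U}=1-\Phi_{b_j,U}+\Phi_{b_j,U\cup\{b_l\}}.
\]
This is symmetric in $j$ and $l$. So by Lemma~\ref{lem:corr}(b), the quantity $\zeta=\sum_{j<l}v(Y_{jl}\mid x^{b_j,b_l})$ has mean $O(\sd)$ over our choices.

\textbf{Most elements of $H$ are almost always in $G$.} Let $y=\sum_{j<l}\E_\sigma Y_{jl}$. Its mean over our choices is $O(\eps_1)$. It never happens that exactly one of $Y_{12},Y_{13},Y_{23}$ equals $1$. So their sum is at most twice the sum of their pairwise products. Round each $Y_{jl}$ to a function of $x^{b_j,b_l}$ and apply Lemma~\ref{lem:corr}(c) to get
\[
y\leq\tfrac23y^2+\tfrac23y+O(\zeta).
\]
Thus $y\leq1/4$ implies $y\lesssim\zeta$. If $\eps_1$ is small, it follows that $y\lesssim\sd$ with probability at least $9/10$. Hence at least $9h/10$ elements $b\in H$ satisfy $\p(b\notin G)\lesssim\sd$. Call these good.

\textbf{The set $G$ is almost constant.} Given $(b_1,U)$, both $b_2$ and $b_3$ are good with probability at least $1/2$. In that case $1-Y_{12}$ and $1-Y_{13}$ are within $O(\sd)$ of $\Phi_{b_1,U}$. Lemma~\ref{lem:corr}(c) then gives $\Var\Phi_{b_1,U}\lesssim\zeta+\sd$. So $\E\Var\Phi_{b_1,U}\lesssim\sd$.

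Regard $\Phi=\Phi_{b_1,U}$ as a function of the set $G$, and let $\pi(G,G')=\p_{b_1,U}(\Phi(G)\neq\Phi(G'))$. By the last bound, we can fix a nonempty set $G'$ with $|G'\triangle H|\leq h/10$ and $\E_G\,\pi(G,G')\lesssim\sd$. It remains to show that
\begin{equation}\label{eq:pi}
\pi(G,G')\gtrsim\min(1,|G\triangle G'|/h),
\end{equation}
since the right side is $\gtrsim\Dist(\tp_G,\tp_{G'})$.

Fix $\lambda$. We have $\Phi(G')=1$ with probability $\gtrsim1$. Given this, $b_1$ is uniform in $H\cap G'$, and $U$ contains each element outside $H\cup G'$ with probability $\lambda$. Hence $\pi(G,G')\gtrsim\min(1,m/h)$, where
\[
m=|(H\cap G')\setminus G|+|G\setminus(H\cup G')|.
\]
If $m\geq h/10$, we are done. Otherwise $|G\triangle H|\leq h/5$, and the same argument applies with $G$ and $G'$ exchanged. The two values of $m$ add up to $|G\triangle G'|$, which proves \eqref{eq:pi}.
\end{proof}

\section{Boundaries between three groups}\label{sec:three}

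Fix a partition $[k]=A\cup B\cup C$, and write $u=(Z,X_0,Y_0)$ accordingly. Put $s=t_B$ and $t=t_C$. An \emph{error} is a nonnegative function $e(u)$ with $\E[F_Ae]\lesssim\delta$. The letter $e$ denotes an error that may change from line to line. Statements involving $e$ are made on the event $f(u)\in A$.

Given $u$ in this event, put
\[
a=f(u),\qquad b(X)=f(Z,X,Y_0),\qquad c(Y)=f(Z,X_0,Y).
\]
Thus $s=\p(b(X)\in B)$ and $t=\p(c(Y)\in C)$, for fresh uniform matrices $X$ and $Y$.

\subsection{Rectangles}

\begin{lemma}\label{lem:rect}
\begin{itemize}
\item[(a)] Let $X,Y$ be independent and uniform. Except with a probability $e$ satisfying $\E[F_Ae]\leq4\delta$, the following hold: $b(X)\in B\cup\{a\}$ and $c(Y)\in C\cup\{a\}$; if $c(Y)=a$ then $f(Z,X,Y)=b(X)$; and if $b(X)=a$ then $f(Z,X,Y)=c(Y)$.
\item[(b)] Let $Y,Y'$ be uniform, coupled so that the pairs of columns $(Y_d,Y'_d)$, $d\in C$, are independent. Then $c(Y)$ and $c(Y')$ are distinct elements of $C$ with probability $\lesssim t^2+e$, where $e$ does not depend on the coupling. The same holds for $B$, with $s$ in place of $t$.
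\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply (C2) to the four sides of the rectangle $\{X_0,X\}\times\{Y_0,Y\}$. If none fails, then $b(X)\in B\cup\{a\}$ and $c(Y)\in C\cup\{a\}$. Also $f(Z,X,Y)$ lies in both $C\cup\{b(X)\}$ and $B\cup\{c(Y)\}$, which gives the rest.

For (b), split $C=C_1\cup C_2$ at random. It suffices to bound the probability that $c(Y)\in C_1$ and $c(Y')\in C_2$. Let $Y^1$ agree with $Y$ on $C_1$ and with $Y_0$ on $C_2$. By (C2), except with probability $e$ we have $c(Y^1)\in C_1\cup\{a\}$, and $c(Y^1)=c(Y)$ unless one of these two lies in $C_2$.

So, up to probability $e$, the event $c(Y)\in C_1$ implies $c(Y^1)\in C_1$, which in turn implies $c(Y)\in C$. The middle event thus has probability at most $t+e$, and it depends only on the columns of $Y$ in $C_1$. Argue in the same way for $Y'$ and $C_2$, and use independence.
\end{proof}

The next lemma is the main step. It says that if $C$ competes with the winner in a nonlinear way, then $B$ can hardly compete at all.

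\begin{lemma}\label{lem:work}
There is an absolute constant $K_0$ such that
\begin{equation}\label{eq:work}
s(1-s)\nl_C\leq K_0\,st(s+t)+e.
\end{equation}
If $|B|=|C|=1$, then
\begin{equation}\label{eq:work1}
s(1-s)\nl_C\leq e\qquad\text{and}\qquad s(1-s)\,t(1-t)\leq2s^2+e.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Sides and depths.} Let $z=u_a$. The \emph{side} of an entry in row $i$ of $X$ or $Y$ records whether it exceeds $z_i$. The entry is \emph{shallow} if it lies in $[z_i/2,(1+z_i)/2]$, and \emph{deep} otherwise. Each entry is shallow with probability $1/2$, independently of its side. Let $x$ and $y$ be the arrays of sides of $X$ and $Y$.

Apply (C1) with $D=A\cup C$ to the alternative $a$, which for fixed $X_0$ is a function of $(Z,Y_0)$. This shows that $\one\{b(X)=a\}$ is within $e$ of a function of $x$. Put
\[
S_B=\{x:\p(b(X)\in B\mid x)\geq1/2\}.
\]
By Lemma~\ref{lem:rect}(a), the events $x\in S_B$, $b(X)\in B$ and $b(X)\neq a$ coincide up to probability $e$.

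Let $\hat b(x)$ be the element of $B$ most likely to equal $b(X)$ given $x$. Lemma~\ref{lem:rect}(b), applied to two samples that are independent given $x$, gives
\begin{equation}\label{eq:label}
\p\bigl(x\in S_B,\ b(X)\in B\setminus\{\hat b(x)\}\bigr)\lesssim s^2+e.
\end{equation}
The left side vanishes if $|B|=1$. Define $S_C$ and $\hat c(y)$ in the same way.

\textbf{The coupling.} Fix a partition $(I,J)$ of the voters. Form $X'$ from $X$ as follows. In each row $i\in I$ in which $Y_{i,\hat c(y)}$ is deep, resample every shallow entry uniformly among the shallow values. Form $Y'$ from $Y$ in the same way, using the rows $j\in J$ in which $X_{j,\hat b(x)}$ is deep. Each of $(X,Y')$ and $(X',Y)$ is a pair of independent uniform matrices.

Passing from $Y$ to $Y'$ changes no comparison with $\hat b$, and passing from $X$ to $X'$ changes no comparison with $\hat c$. So by (C1) with $D=A\cup B$ and with $D=A\cup C$, except with probability $e$,
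\begin{equation}\label{eq:inv}
F_{\hat b}(Z,X,Y')=F_{\hat b}(Z,X,Y)\qquad\text{and}\qquad F_{\hat c}(Z,X',Y)=F_{\hat c}(Z,X,Y).
\end{equation}

Let $x',y'$ be the sides of $X',Y'$, and consider the event
\[
\mathcal E=\{x\in S_B,\ x'\notin S_B,\ y\in S_C,\ y'\notin S_C\}.
\]
On $\mathcal E$, outside the exceptional events above, Lemma~\ref{lem:rect}(a) gives $f(Z,X,Y')=\hat b$ and $f(Z,X',Y)=\hat c$. Then \eqref{eq:inv} says that both $\hat b$ and $\hat c$ win at $(Z,X,Y)$, which is impossible. The event in \eqref{eq:label} is independent of $\{y\in S_C\}$, and symmetrically. Hence
\[
\p(\mathcal E)\lesssim\Omega+e,
\]
where $\Omega=0$ if $|B|=|C|=1$, and $\Omega=st(s+t)$ otherwise.

\textbf{Independence.} The set of resampled entries of $X$ is determined by depths in the rows $I$. The corresponding set for $Y$ is determined by depths in the rows $J$. Given $(x,y)$, these two sets are independent, and their laws do not depend on $(x,y)$. Therefore $(x,x')$ and $(y,y')$ are independent.

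Each entry of $X$ in the rows $I$ is resampled with probability $1/4$. Expanding $\one_{S_B}$ in the Fourier basis of the sides gives $\p(x\in S_B,x'\notin S_B)\geq\frac14\|\Delta_I\one_{S_B}\|_2^2$. The same holds for $C$ and $J$. Thus
\[
\|\Delta_I\one_{S_B}\|_2^2\,\|\Delta_J\one_{S_C}\|_2^2\lesssim\Omega+e.
\]
Now let $(I,J)$ be random. If $T,T'$ are nonempty sets of voters and are not the same singleton, then $T$ meets $I$ and $T'$ meets $J$ with probability at least $1/4$. Writing $V_B=\Var\one_{S_B}$ and $V_C=\Var\one_{S_C}$, we obtain
\begin{equation}\label{eq:VV}
V_BV_C-\sum_iW_i(\one_{S_B})W_i(\one_{S_C})\lesssim\Omega+e.
\end{equation}

\textbf{Conclusion.} The left side of \eqref{eq:VV} is at least $V_BW(\one_{S_C})$, and $V_B\geq s(1-s)-e$. Next apply \eqref{eq:W} to the functions $\one\{c(Y)=d\}$, $d\in C$. If at most one element of $C$ wins at the four points, their squared mixed differences add up to that of $\one\{c(Y)\in C\}$. So Lemma~\ref{lem:rect}(b) gives
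\[
\nl_C\lesssim W(\one_{S_C})+t^2\one\{|C|>1\}+e.
\]
This proves \eqref{eq:work} and the first part of \eqref{eq:work1}.

If $|B|=|C|=1$, each row carries one bit. Then $W_i(\one_{S_C})\leq\Var x_i$, and so
\[
W_i(\one_{S_B})W_i(\one_{S_C})\leq\Cov(\one_{S_B},x_i)^2\leq\p(S_B)^2.
\]
At most one $i$ has $W_i(\one_{S_C})>V_C/2$. The left side of \eqref{eq:VV} is therefore at least $V_BV_C/2-\p(S_B)^2$. This gives the second part of \eqref{eq:work1}.
\end{proof}

\subsection{Domination}

\begin{definition}
For disjoint $P,B\subseteq[k]$, let $\dom(P,B)$ be the supremum of $\E w$ over all functions $w=w(u_{-B})$ with values in $[0,1]$ such that
\begin{equation}\label{eq:dom}
\E[w(1-F_P)]\leq\sd\,\E w+4\delta.
\end{equation}
\end{definition}

Informally, this is the probability that $P$ wins wherever the alternatives in $B$ are placed.

\begin{lemma}\label{lem:dom}
\begin{itemize}
\item[(a)] $\min(\dom(B,C),\dom(C,B))\leq5\sd$.
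\item[(b)] Let $\xi=\xi(u)$ satisfy $0\leq\xi\leq t$ and $s(1-s)\xi\leq e$. Then for every $P\subseteq A$, both $\dom(C,B)$ and $\dom(P,B)$ are at least $\E[F_P\xi]-O(\sd)$.
\item[(c)] If $|B|=|C|=1$, then every such $\xi$ satisfies $\E[F_A\xi]\lesssim p_A(1-p_B)+\sd$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take functions $w(Z,Y)$ and $w'(Z,X)$ that satisfy \eqref{eq:dom} for $(C,B)$ and $(B,C)$. Scaling one down, assume that both have mean $\mu$. Let $Z'$ be an independent copy of $Z$. Then $w(Z,Y)$ and $w'(Z',X)$ are independent, so
\[
\mu^2\leq\p\bigl(f(Z,X,Y)\in C,\ f(Z',X,Y)\in B\bigr)+2(\sd\mu+4\delta)\leq2\sd\mu+9\delta
\]
by (C2). Hence $\mu\leq5\sd$.

(b) Since $\E[F_A\mid u_{-B}]\leq1-s$, the event $s\geq1-\sd$ contributes at most $\sd$ to $\E[F_P\xi]$. By hypothesis, the event $\sd<s<1-\sd$ contributes $O(\sd)$. Hence
\[
\E[F_P\,t\,\one\{s\leq\sd\}]\geq\E[F_P\xi]-O(\sd).
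\]
Define
\[
w_P(Z,Y_0)=\p\bigl(f(u)\in P,\ s\leq\sd\bigm|Z,Y_0\bigr),\qquad
w_C(Z,Y)=\p\bigl(f(u)\in A,\ s\leq\sd,\ c(Y)\in C\bigm|Z,Y\bigr).
\]
Both have mean at least $\E[F_P\,t\,\one\{s\leq\sd\}]$. When $s\leq\sd$, a fresh $X$ has $b(X)\in B$ with probability at most $\sd$. Otherwise Lemma~\ref{lem:rect}(a) gives $f(Z,X,Y_0)=a$ and $f(Z,X,Y)=c(Y)$, outside its exceptional event. So both functions satisfy \eqref{eq:dom}.

(c) Let $\mathcal U=\{Y:\p(f\in B\mid Y)\leq1/2\}$, so that $\p(\mathcal U)\leq2(1-p_B)$. Since $w_C\leq\E[F_A\mid Z]$, we have $\E[w_C\one_{\mathcal U}]\leq2p_A(1-p_B)$. Off $\mathcal U$, (C2) and \eqref{eq:dom} give
\[
\tfrac12\E[w_C(1-\one_{\mathcal U})]\leq\E[w_C(Z,Y)F_B(Z',X,Y)]\leq\delta+\E[w_C(1-F_C)]\lesssim\sd.
\]
Finally, $\E w_C\geq\E[F_A\xi]-O(\sd)$ by the proof of (b).
\end{proof}

\section{The structure of consistent SCFs}\label{sec:structure}

\subsection{Division into cases}

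We now prove Theorem~\ref{thm:structure}. Label the alternatives so that $p_1\geq p_2\geq\dots\geq p_k$. Put $R=\{3,\dots,k\}$ and $r=p_R$. We will fix absolute constants $\theta,m,\eta,r_1,r_0,K$ in this order, each in terms of the previous ones.

Suppose that $r\leq K\sd$. Then $F_1$ is within $r$ of $1-F_2$, so Lemmas~\ref{lem:sum} and~\ref{lem:corr}(b) give $v(F_1\mid x^{1,2})\lesssim\sd$, and we are done. If $f$ is within $\eps_1$ of a dictator on at least three alternatives, we are done by Lemma~\ref{lem:near}.

Assume that neither holds. We derive a contradiction. Since $K$ is chosen last, terms of order $\sd$ are negligible against any fixed multiple of $r$.

Every dictator on at most two alternatives is at distance at least $r$ from $f$. So Lemma~\ref{lem:FKN} shows that for each fixed $\beta>0$,
\begin{equation}\label{eq:NL}
r\geq\beta\ \text{ and }\ \beta\leq p_C\leq1-\beta\qquad\Longrightarrow\qquad W(F_C)\geq\frac{\min(\eps_1,\beta)}{2K_\beta}.
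\end{equation}
There are two cases: $p_3\leq\eta r$ and $p_3>\eta r$.

\subsection{Many light alternatives}

Assume that $p_3\leq\eta r$, where $\eta=1/(2m)\leq1/4$. In this subsection implied constants do not depend on $\theta$ or $m$.

First, $\sum_{d\in R}W(F_d)\gtrsim r$. If $r$ is below a small absolute constant, this follows from Lemma~\ref{lem:small} and \eqref{eq:Wsum}. Otherwise choose $C\subseteq R$ with $r/4\leq p_C\leq r/2$, and use \eqref{eq:NL} and \eqref{eq:Wsum}.

Put $p=r/m$, and split $R$ greedily into $m$ blocks of mass at most $2p$. By Corollary~\ref{cor:glue}, $\sum_C\E\nl_C\gtrsim r$, where the sum is over blocks. Each term is at most $2p$. So for an absolute $c_2>0$, at least $c_2m$ blocks satisfy $\E\nl_C\geq c_2p$. Call these blocks \emph{rich}.

For distinct blocks put $\chi(B,C)=\E[t_BF_C]+\E[t_CF_B]$. Since $\sum_C\E[t_BF_C]\leq p_B\leq2p$,
\begin{equation}\label{eq:pair}
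\text{any }\ell\geq2\text{ blocks include two with }\chi(B,C)\leq\frac{4p}{\ell-1}.
\end{equation}

\begin{lemma}\label{lem:thick}
At most $1+64/\theta^2$ blocks satisfy $\E t_C^2>\theta p$.
\end{lemma}

\begin{proof}
Otherwise \eqref{eq:pair} gives two such blocks $B,C$ with $\chi=\chi(B,C)\leq\theta^2p/16$. Write $u=(Z,X,Y)$ as in Section~\ref{sec:three}, and let primes denote independent copies. Put $\beta(Z)=\E[F_B\mid Z]$ and $\gamma(Z)=\E[F_C\mid Z]$.

The number $\E t_B^2$ is the probability that $B$ wins at both $(Z,X,Y)$ and $(Z,X',Y)$. Replace $Y$ by $Y'$ in the second profile. The winner leaves $B$ only if it moves to $C$ or (C2) fails. So $\E\beta^2\geq\E t_B^2-\chi-\delta\geq\theta p/2$. Likewise $\E\gamma^2\geq\theta p/2$.

Next consider the path
\[
(Z,X,Y)\to(Z,X,Y')\to(Z',X,Y')\to(Z',X',Y').
\]
Given $Z$ and $Z'$, it starts with a winner in $B$ and ends with a winner in $C$ with probability $\beta(Z)\gamma(Z')$. If this happens and (C2) holds at all three steps, then the two middle winners lie in $B\cup C$ and are equal. So the first or the last step changes the winner from $B$ to $C$. Therefore
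\[
\beta(Z)\gamma(Z')\leq\chi_1(Z)+\chi_2(Z')+\chi_3(Z,Z'),
\]
with nonnegative functions satisfying $\E\chi_1+\E\chi_2=\chi$ and $\E\chi_3\leq3\delta$. Multiplying by $\beta(Z)\gamma(Z')$ and averaging,
\[
\theta^2p^2/4\leq\E\beta^2\,\E\gamma^2\leq2p\chi+3\delta\leq\theta^2p^2/8+3\delta.
\]
This is false when $K$ is large.
\end{proof}

Take $m$ large in terms of $\theta$. By Lemma~\ref{lem:thick} and \eqref{eq:pair}, there are rich blocks $B,C$ for which $\E t_B^2$, $\E t_C^2$ and $\chi(B,C)$ are all at most $\theta p$. Let $A=[k]\setminus(B\cup C)$, and put
\[
\xi=\bigl(\nl_C-2K_0t(s+t)\bigr)_+\one\{s\leq1/2\}.
\]
By \eqref{eq:work}, $s(1-s)\xi\leq e$. Since $\nl_C\leq t$, we have $\nl_C-\xi\lesssim t(s+t)$. Hence
\[
\E[F_A\xi]\geq\E\nl_C-\E[t(F_B+F_C)]-O(\E[t(s+t)])\geq c_2p-O(\theta p).
\]
For small $\theta$, Lemma~\ref{lem:dom}(b) gives $\dom(C,B)>5\sd$. By symmetry $\dom(B,C)>5\sd$. This contradicts Lemma~\ref{lem:dom}(a).

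\subsection{Three heavy alternatives}

Assume that $p_3>\eta r$. For distinct $x,y\in\{1,2,3\}$, write $x\succ y$ if $\dom(\{x\},\{y\})>5\sd$. By Lemma~\ref{lem:dom}(a), we cannot have both $x\succ y$ and $y\succ x$.

Call $x$ \emph{nonlinear} if $W(F_x)\geq\gamma p_x$ for a constant $\gamma>0$ fixed before $K$. In that case, Cauchy--Schwarz and Corollary~\ref{cor:glue} give
\begin{equation}\label{eq:CS}
\E[\nl_x(1-F_x)]=\E[\nl_x(1-t_x)]\geq\E\Bigl[\frac{\nl_x^2}{t_x}\Bigr]\geq\frac{(\E\nl_x)^2}{p_x}\gtrsim\gamma^2p_x.
\end{equation}

\begin{lemma}\label{lem:tri}
Let $\{x,y,z\}=\{1,2,3\}$, and let $x$ be nonlinear. Then one of the following holds:
\[
x\succ y\text{ and }x\succ z;\qquad x\succ z\text{ and }y\succ z;\qquad x\succ y\text{ and }z\succ y.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:CS}, $\E[F_P\nl_x]\gtrsim\gamma^2p_x$ for one of the sets $P=\{4,\dots,k\}$, $P=\{y\}$ and $P=\{z\}$. Apply \eqref{eq:work1} and Lemma~\ref{lem:dom}(b) with $C=\{x\}$ and $\xi=\nl_x$, taking for $B$ each of $\{y\}$ and $\{z\}$ that is disjoint from $P$.
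\end{proof}

In particular, a nonlinear alternative dominates at least one of the other two. So it cannot be dominated by both.

\medskip
\noindent\textbf{Case 1: $r\geq r_0$.} By \eqref{eq:NL} with $\beta=\eta r_0$, all three alternatives are nonlinear. None of them is dominated by both others, so the first option of Lemma~\ref{lem:tri} holds for each. This gives $1\succ2$ and $2\succ1$, a contradiction.

\medskip
In the remaining cases $r<r_0$. If $r_0$ is small in terms of $\eta$, Lemma~\ref{lem:small} with $T=\{1,2\}$ gives $W(F_3)\geq p_3/2$. So $3$ is nonlinear, and it suffices to prove that $1\succ3$ and $2\succ3$.

\medskip
\noindent\textbf{Case 2: $r<r_0$ and $p_2\leq r_1$.} We have $1-p_1=p_2+r\leq2p_2/\eta$. If $r_1$ is small in terms of $\eta$, Lemma~\ref{lem:small} with $T=\{1\}$ gives $W(F_2)\geq p_2/2$. By \eqref{eq:CS}, $\E[(F_1+F_R)\nl_2]\gtrsim p_2$.

Lemma~\ref{lem:dom}(c) with $B=\{1\}$, $C=\{2\}$ and $\xi=\nl_2$ gives $\E[F_R\nl_2]\lesssim(p_2/\eta)^2+\sd$. So $\E[F_1\nl_2]\gtrsim p_2$ when $r_1$ is small. Now apply Lemma~\ref{lem:dom}(b) with $B=\{3\}$, $C=\{2\}$ and $P=\{1\}$.

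\medskip
\noindent\textbf{Case 3: $r<r_0$ and $p_2>r_1$.} Take $B=\{3\}$ and $C=\{2\}$. Since $p_2\leq1/2$, Corollary~\ref{cor:glue} gives $\E[t(1-t)]\gtrsim p_2$. By Cauchy--Schwarz,
\[
\E[(1-F_2)\,t(1-t)]=\E[t(1-t)^2]\gtrsim p_2.
\]
Put $\xi=(t(1-t)-4s)_+$. Where $\xi>0$ we have $s\leq1/2$, so the second part of \eqref{eq:work1} gives $s(1-s)\xi\leq e$. Since $\E s=p_3\leq r$,
\[
\E[F_1\xi]\geq\E[(1-F_2)\,t(1-t)]-5r\gtrsim r_1,
\]
provided that $r_0$ is small in terms of $r_1$. Lemma~\ref{lem:dom}(b) with $P=\{1\}$ gives $1\succ3$ and $2\succ3$.

This completes the proof of Theorem~\ref{thm:structure}.\qed

\section{Proofs of the main results concluded}\label{sec:end}

It remains to pass from a function of $x^{a,b}$ to an increasing one. For Boolean $g$ on $\{0,1\}^n$ and $T\subseteq[n]$, let $\dist_T(g)$ be the distance from $g$ to the Boolean functions that are increasing in the coordinates in $T$.

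\begin{lemma}\label{lem:blocks}
If $T_1,\dots,T_k$ partition $[n]$, then $\dist(g)\leq4\sum_j\dist_{T_j}(g)$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the least squares projection onto the real functions that are increasing in the coordinates in $T_j$. It acts separately on each subcube with free coordinates $T_j$, where it preserves means and the pointwise order of functions~\cite[Chapter~1]{RWD}. Hence it preserves monotonicity in the other coordinates. It is also an $L^1$ contraction, because
\[
\E(\Pi_j\phi-\Pi_j\psi)_+\leq\E[\Pi_j\max(\phi,\psi)-\Pi_j\psi]=\E(\phi-\psi)_+.
\]
So $h=\Pi_1\cdots\Pi_kg$ is increasing, and $\|h-g\|_1\leq\sum_j\|\Pi_jg-g\|_1\leq2\sum_j\dist_{T_j}(g)$. Round $h$ at $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa=\E\sqrt N$ and $\kappa_2=\E\sqrt{N_2}$. For each of the two claims we may assume that the quantity in question is at most $1$. By Corollary~\ref{cor:global} and Lemma~\ref{lem:local}, $f$ is $\delta$-consistent with $\delta\lesssim\kappa$, respectively $\delta\lesssim k^6\kappa_2$.

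Apply Theorem~\ref{thm:structure}. If $f$ is within $O(\sd)$ of a dictator, we are done. Otherwise $f$ is within $O(\sd)$ of a SCF that equals $a$ when $g(x^{a,b})=1$ and equals $b$ when $g(x^{a,b})=0$. Then $\eps\lesssim\sd+\dist(g)$.

Partition the profiles into cubes, in which each voter may exchange the positions of $a$ and $b$. Each cube is parametrized by $x^{a,b}$. Suppose that $F_a$ decreases along an edge in direction $i$, so that raising $a$ changes the winner from $a$ to some $d$. If voter $i$ prefers $d$ to $a$ at the lower endpoint, she can manipulate there. Otherwise she prefers $a$ to $d$ at the upper endpoint too, and can manipulate there. Applying Theorem~\ref{thm:KMS} on each cube and averaging gives $\dist(g)\lesssim\kappa+\sd$. Hence $\eps\lesssim\sqrt\kappa$.

For the second claim, form a set $T$ by keeping, with probability $1/2$, each voter who has $a$ and $b$ adjacent. Then $T$ contains each voter independently with probability $1/k$, and it is independent of $x^{a,b}$. The same argument, on the cubes in which only the voters in $T$ exchange $a$ and $b$, gives $\E\dist_T(g)\lesssim\kappa_2+\sd$. Each block of a uniformly random partition of $[n]$ into $k$ labeled blocks has the law of $T$. So Lemma~\ref{lem:blocks} gives $\eps\lesssim k(\kappa_2+\sd)\lesssim k^4\sqrt{\kappa_2}$.

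The bounds on probabilities follow from $\sqrt N\leq\sqrt n\,\one_M$ and $\sqrt{N_2}\leq\sqrt n\,\one_{M_2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take two disjoint sets of $m=\lfloor n/2\rfloor$ voters. Let $X$ count the voters in the first set who prefer $b$ to $a$. Let $Y$ count those in the second set who prefer $c$ to $a$. Let $\ell$ be the largest integer with $q=\p(X\geq\ell)\geq2\eps$. If $c_1$ is small, then $m/2\leq\ell\leq3m/4$, $q\lesssim\eps$ and $q\leq1/4$. Define
\[
f=\begin{cases}b&\text{if }X\geq\ell,\\c&\text{if }X<\ell\text{ and }Y\geq\ell,\\a&\text{otherwise.}\end{cases}
\]
Each of $a,b,c$ wins with probability at least $\eps$, so $f$ is $\eps$-far from every SCF with at most two values. Also $p_a\geq9/16$, while a dictator on three or more alternatives elects $a$ with probability at most $1/3$. Hence $\Dist(f,\NONMANIP)\geq\eps$.

Voters in the second set can only decide between $a$ and $c$, and they do so monotonically. When $Y<\ell$, the same holds for the first set with $a$ and $b$. So manipulation requires $Y\geq\ell$ and $X\in\{\ell-1,\ell\}$.

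Put $L=\log(1/\eps)$. Hoeffding's inequality gives $\ell-m/2\lesssim\sqrt{mL}$. For the first $\sqrt{m/L}$ values $j\geq\ell-1$, the ratio $\p(X=j+1)/\p(X=j)=(m-j)/(j+1)$ is therefore bounded away from $0$ and is at least $1-O(\sqrt{L/m})$. Thus $\p(X\in\{\ell-1,\ell\})\lesssim q\sqrt{L/m}$. Since $X$ and $Y$ are independent, $\p(\sigma\in M)\lesssim q^2\sqrt{L/m}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anon}]
By the Chernoff bound, every ranking is held by at least $n/(2k!)$ voters, except with probability at most $k!\,e^{-n/(8k!)}$. If one voter can manipulate an anonymous SCF, so can every voter with the same ranking. Outside the exceptional event we therefore have $N\geq\sqrt{n/(2k!)}\sqrt N$. By Theorem~\ref{thm:main},
\[
\E N\geq\sqrt{\frac n{2k!}}\Bigl(c_0\eps^2-\sqrt n\,k!\,e^{-n/(8k!)}\Bigr).\qedhere
\]
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
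\item Is $\E\sqrt N\gtrsim\eps^2\sqrt{\log(1/\eps)}$? This would match Theorem~\ref{thm:upper} up to a constant. We expect the answer to be yes, by analogy with Talagrand's inequality for small sets~\cite{Tal}.
\item What is the correct power of $k$ in the bound for $\p(\sigma\in M_2)$? It lies between $1$ and $8$.
\item Can $k!$ be replaced by a polynomial in $k$ in Corollary~\ref{cor:anon}?
\item Our proof uses independent utilities throughout. What remains true for other distributions of the rankings?
\end{itemize}

\end{document}
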